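\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
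\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fkp}{\mathfrak{p}}
\newcommand{\fkn}{\mathfrak{n}}
\newcommand{\ra}{\rightarrow}
\def\tilde{\widetilde}
\def\hat{\widehat}

\begin{document}
\title[On the integral cohomology of Shimura varieties]{On the integral cohomology of compact unitary group Shimura varieties for almost all $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scholze and Shin described the cohomology of Kottwitz' unitary Shimura varieties at split places, as a virtual representation over $\Qb_\ell$. We prove an integral form of their theorem for all but finitely many $\ell$. It is an isomorphism of modules over the Hecke algebra and the global Galois group, valid in each degree. There is no hypothesis on the signature, the level or the residual Galois representations, and the nontempered part is included. In particular, the cohomology modulo $\ell$ is a semisimple Galois module for almost all $\ell$. We also prove the torsion analogue of the weight-monodromy conjecture at every finite place, for these varieties and in the endoscopic cases of Scholze and Shin.

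Along the way we show that, for a regular algebraic conjugate selfdual cuspidal representation of $\GL_n$, local-global compatibility with monodromy survives reduction modulo almost all $\ell$. This gives residual irreducibility for almost all $\ell$ whenever the representation comes from a division algebra.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Our subject is the Galois action on the cohomology of Shimura varieties with integral and with torsion coefficients, including the places of bad reduction. We start from the known description with rational coefficients.

Let $F$ be a CM field with maximal totally real subfield $F_0$, and let $D$ be a central division algebra over $F$ of dimension $n^2$ with an involution of the second kind. Let $\bG/\Q$ be the associated group of unitary similitudes, and let $\Sh$ be one of the compact Shimura varieties for $\bG$ studied by Kottwitz, \cite{Ko}. We assume $\dim\Sh>0$ and denote the reflex field by $E$. Fix an irreducible algebraic representation $\xi$ of $\bG$, with associated local system $\cF_\xi$. Call a prime $p$ \emph{split} if all places of $F_0$ above $p$ split in $F$ and $D$ is split above $p$. For a place $\fkp$ of $E$ above a split prime $p\neq\ell$, the main theorem of Scholze and Shin, \cite[Theorem 1.1]{SS}, states that
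\begin{equation}\label{e:SS}
\sum_i(-1)^iH^i(\Sh,\cF_\xi)=\sum_{\pi_f}a(\pi_f)\,\pi_f\otimes(r_{-\mu}\circ\varphi_{\pi_p}|_{W_{E_\fkp}})|\cdot|^{-\dim\Sh/2}
\end{equation}
in the Grothendieck group of $\Qb_\ell$-representations of $\bG(\A_f^p)\times\bG(\Z_p)\times W_{E_\fkp}$. The integers $a(\pi_f)$ and the representation $r_{-\mu}$ of the $L$-group are those of \cite{Ko}.

With coefficients in $\Qb_\ell$, much more is known today. Shen, \cite{Shen}, and Chi and Haines, \cite{ChH}, allow $D$ to ramify above $p$. Daniels, van Hoften, Kim and Zhang, \cite{DHKZ}, \cite{DHKZ2}, relate the cohomology of far more general Shimura varieties to the correspondence of Fargues and Scholze. For the varieties considered here, base change and the work of Caraiani, \cite{Ca}, determine each cohomology group up to semisimplification, and also its monodromy operators; cf.\ Propositions \ref{p:rational} and \ref{p:criterion}(a). Semisimplicity of the Galois action has been proved under assumptions on the image of Galois by Fayad and Nekov\'a\v{r}, \cite{FN}, and by Lee, \cite{Lee}.

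These results do not identify the lattice given by integral cohomology. Its reduction modulo $\ell$ could contain nonsplit extensions, and its monodromy operators could degenerate. For a fixed smooth projective variety, one expects each of these to happen for only finitely many $\ell$. The first expectation, cf.\ \cite[\S10]{SeMot}, is a theorem of Faltings and Zarhin for abelian varieties, \cite{Za}. The second is the integral content of the torsion weight-monodromy conjecture of Ito, \cite{Ito}, who proved it for abelian varieties, surfaces, $p$-adically uniformized varieties and complete intersections in toric varieties. We prove both for $\Sh$, and we determine the lattice.

Fix $\Qb\subset\C$, and write $\Gamma_L$ for the absolute Galois group of a field $L$. A finite place $\lambda$ of $\Qb$ above $\ell$ gives an algebraic closure $\Qb_\lambda\supset\Qb$ of $\Q_\ell$, with ring of integers $\cO_\lambda$ and residue field $k_\lambda$. By \emph{almost all} $\lambda$ we mean all except those above finitely many $\ell$. Fix a neat level $K\subset\bG(\A_f)$. For almost all $\lambda$, fixed models of $\xi$ and of the Hecke modules $\pi_f^K$ give lattices $\cF_{\xi,\cO_\lambda}$ and $\pi^K_{f,\lambda}$. We put
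\[
H^i_\lambda=H^i_{\mathrm{et}}(\Sh_K\otimes_E\Qb,\cF_{\xi,\cO_\lambda})\ .
\]
Each $\pi_f$ occurring in the cohomology determines a factorization $n=md$ and representations $\rho_0:\Gamma_F\ra\GL_m(\cO_\lambda)$; the tempered case is $d=1$. For any CM type $\Phi$ of $F$, the integral counterpart of the Galois factor in \eqref{e:SS} is
\[
\bigoplus_iV^i_\lambda(\pi_f)=\chi\otimes\bigotimes_{\tau\in\Phi}{\bigwedge}^{a_\tau}\big(\rho_0^\tau\oplus\rho_0^\tau(-1)\oplus\dots\oplus\rho_0^\tau(1-d)\big)\ .
\]
Here $(a_\tau,n-a_\tau)$ is the signature at $\tau$, $\chi$ is a character, and the grading is by weight; the details are in Section \ref{s:rational}. This is a representation of the stabilizer $\Gamma_{E'}$ of $\Phi$ in $\Gamma_E$. One can arrange that $E'=E$ unless some signature is $(n/2,n/2)$.

\begin{thm}\label{t:main}
For almost all $\lambda$, the following statements hold in every degree $i$.
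\begin{enumerate}
\item[(i)] There is an isomorphism
\[
H^i_\lambda\cong\bigoplus_{\pi_f}\pi^K_{f,\lambda}\otimes_{\cO_\lambda}V^i_\lambda(\pi_f)^{\oplus|a(\pi_f)|}
\]
which is equivariant for $\Gamma_{E'}$ and for all Hecke operators prime to $\ell$.
\item[(ii)] The $\Gamma_E$-representation $H^i_{\mathrm{et}}(\Sh_K\otimes_E\Qb,\cF_{\xi,k_\lambda})=H^i_\lambda\otimes k_\lambda$ is semisimple.
\item[(iii)] At every finite place $\fkp\nmid\ell$ of $E$, all powers of the monodromy operator on $H^i_\lambda$ have torsion-free cokernel, and the monodromy filtration on $H^i_\lambda\otimes k_\lambda$ is the reduction of the weight filtration.
\end{enumerate}
\end{thm}

For trivial $\xi$, part (iii) is Ito's conjecture for $\Sh_K$. At split places we get the following form of \eqref{e:SS} modulo $\lambda$. Note that a Weil-Deligne representation over $\Qb$ can be reduced modulo almost all $\lambda$.

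\begin{cor}\label{c:split}
Let $\fkp$ lie above a split prime $p$. For almost all $\lambda$, the Frobenius semisimple Weil-Deligne representation of $W_{E_\fkp}$ attached to $\bigoplus_iH^i_\lambda\otimes k_\lambda$ is the reduction of
\[
\bigoplus_{\pi_f}\pi_f^K\otimes\big((r_{-\mu}\circ\varphi_{\pi_p})|\cdot|^{-\dim\Sh/2}\big)^{\oplus|a(\pi_f)|}\ .
\]
The isomorphism respects the monodromy operators and all Hecke operators prime to $\ell$, including those at $p$.
\end{cor}

The proof rests on a statement about $\GL_m$ alone. Let $\Pi$ be a regular algebraic conjugate selfdual cuspidal automorphic representation of $\GL_m(\A_L)$, for a CM field $L$. Let $\bar\rho_{\Pi,\lambda}$ be the \emph{semisimplified} reduction of its $\lambda$-adic Galois representation.

\begin{thm}\label{t:lgc}
Let $v$ be a finite place of $L$. For almost all $\lambda$, the Frobenius semisimple Weil-Deligne representation attached to $\bar\rho_{\Pi,\lambda}|_{W_{L_v}}$, with its monodromy operator, is the reduction of the Langlands parameter of $\Pi_v|\det|^{(1-m)/2}$.
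\end{thm}

\begin{cor}\label{c:irred}
Assume that $\Pi$ is square-integrable at some finite place, or that it is the Jacquet-Langlands transfer of a representation of a central division algebra over $L$. Then $\bar\rho_{\Pi,\lambda}|_{\Gamma_{L(\zeta_\ell)}}$ is irreducible for almost all $\lambda$.
\end{cor}

If $\Pi$ has a supercuspidal component, residual irreducibility is a local matter. In that case, Liu, Tian, Xiao, Zhang and Zhu, \cite{LTXZZ2}, use automorphy lifting to show that the ramification does not drop modulo almost all $\lambda$. We argue in the opposite direction, from monodromy to irreducibility. For $\Pi$ with a Steinberg component, the results known to us give Corollary \ref{c:irred} for a set of $\ell$ of density one, \cite{BLGGT}, \cite{PSW}, or in rank at most $6$, \cite{Hui}.

Finally, part (iii) of the main theorem extends to the presence of endoscopy.

\begin{thm}\label{t:endo}
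Consider a Shimura variety and a representation $\Pi$ as in (Case ST) or (Case END) of \cite[Theorem 1.3]{SS}. Then, for almost all $\lambda$, statement (iii) of Theorem \ref{t:main} holds for the $\Pi$-part of $H^i_\lambda$.
\end{thm}

We expect (i) and (ii) to have analogues for all compact unitary Shimura varieties, but we cannot prove this; see Remark \ref{r:endo}. Some exceptional $\lambda$ must be allowed in Theorem \ref{t:main}, as the component groups of Jacobians of Shimura curves show. Our proof gives no effective bound for them.

The proof has two halves. For Theorem \ref{t:lgc}, we return to the geometry used by Taylor and Yoshida, \cite{TY}, and by Caraiani. There, the $\Pi$-part of the cohomology of each stratum of the special fibre lies in the middle degree. The theorems of Gabber, \cite{Ga}, and of Katz and Messing, \cite{KM}, make this vanishing uniform in $\lambda$, so that the weight spectral sequence degenerates integrally. Gabber's theorem is used in a similar way in \cite{Ito}, and localized integral weight spectral sequences appear in \cite{LTXZZ1}. To pass to the semisimplification modulo $\lambda$ without losing monodromy, we use Serre's method for recognizing reductions of Hecke characters, \cite{Se72}.

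For parts (i) and (ii) of Theorem \ref{t:main}, the difficulty is that $\rho_0$ may have small image, so that $V^i_\lambda(\pi_f)$ is very reducible. We deform $\pi_f$ at Taylor-Wiles places, in the form introduced by Thorne, \cite{Th}. Although $\pi_f$ may occur in many degrees, these all have the same parity, and therefore each cohomology group deforms flatly. The deformed representations have large monodromy, and the method of Nekov\'a\v{r}, \cite{Ne}, shows that their cohomology is semisimple. We then differentiate the action of inertia at the auxiliary places with respect to the deformation parameter. This gives an action of the Lie algebra $\mathfrak{gl}_m^\Phi$ on the integral cohomology, and this action determines the lattice.

Section \ref{s:rational} collects the known results with rational coefficients. Theorem \ref{t:lgc} is proved in Sections \ref{s:purity} and \ref{s:lgc}, and Corollary \ref{c:irred} in Section \ref{s:irred}. Sections \ref{s:large} and \ref{s:aux} contain the deformation argument, and the last two sections deduce Theorems \ref{t:main} and \ref{t:endo}. A reader who wants only the statements about monodromy can skip Sections \ref{s:irred} to \ref{s:aux}.

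\section{The cohomology with rational coefficients}\label{s:rational}

Nothing in this section is new. We normalize the local Langlands correspondence as in \cite{SS}, so that the cyclotomic character $\epsilon$ corresponds to $|\cdot|$. Purity of Weil-Deligne representations is recalled in Section \ref{s:purity}.

\begin{thm}[\cite{HT}, \cite{TY}, \cite{Shin}, \cite{CH}, \cite{Ca}]\label{t:galois}
Let $\Pi$ be as in Theorem \ref{t:lgc}. There are semisimple representations $\rho_{\Pi,\lambda}:\Gamma_L\ra\GL_m(\Qb_\lambda)$ with the following properties.
\begin{enumerate}
\item[(a)] For every finite $v$, the component $\Pi_v$ is tempered. The parameter $R_v$ of $\Pi_v|\det|^{(1-m)/2}$ is defined over $\Qb$ and pure of weight $m-1$. If $v\nmid\ell$, it is the Frobenius semisimple Weil-Deligne representation of $\rho_{\Pi,\lambda}$ at $v$.
\item[(b)] At $v|\ell$, the representation $\rho_{\Pi,\lambda}$ is de Rham, with distinct Hodge-Tate weights bounded independently of $\lambda$. It is crystalline if $\Pi_v$ is unramified.
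\end{enumerate}
\end{thm}

By (b) and Fontaine-Laffaille theory, \cite[Th\'eor\`eme 5.3]{FL}, there is a constant $C$ such that for almost all $\lambda$:
\begin{itemize}
\item[(FL)] the characters of inertia at $v|\ell$ occurring in $\bar\rho_{\Pi,\lambda}$ are products of fundamental characters with exponents of absolute value at most $C$.
\end{itemize}
This property persists under tensor products and restriction to a fixed finite extension. By an \emph{automorphic system} we mean a family of representations obtained from some $(\rho_{\Pi,\lambda})_\lambda$ by conjugating with an element of $\Gamma_\Q$, restricting to an open subgroup, and twisting by an algebraic Hecke character.

Return to the group $\bG$. Let $H^i(\pi_f)$ be the multiplicity space of $\pi_f$ in $H^i(\Sh,\cF_\xi)$, with coefficients in $\Qb_\lambda$.

\begin{thm}[{\cite[A.5.2]{CL}, \cite{HL}, \cite{Lab}, \cite[Theorem 5.1]{Bad}}]\label{t:bc}
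Assume that $H^i(\pi_f)\neq0$ for some $i$. Then there is a conjugate selfdual discrete automorphic representation $\Pi$ of $\GL_n(\A_F)$, with the infinitesimal character of an algebraic representation, which is a Jacquet-Langlands transfer from $D^\times$. It is the base change of the restriction of $\pi_f$ to the unitary group at all places where the data are unramified, and at all places split in $F/F_0$ where $D$ is split.
\end{thm}

The older literature assumes that $D$ is locally either split or a division algebra in order to pass from $D^\times$ to $\GL_n$; this is unnecessary by \cite{Bad}. By \cite{MW}, $\Pi$ is the Speh representation $\mathrm{Sp}(\Pi_0,d)$ of a unitary cuspidal representation $\Pi_0$ of $\GL_m(\A_F)$, where $n=md$. A character twist of $\Pi_0$ is regular algebraic and conjugate selfdual. We thus get an automorphic system $\rho_0$ corresponding to $\Pi_0|\det|^{(d-n)/2}$, and
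\[
\rho=\rho_0\oplus\rho_0\epsilon^{-1}\oplus\dots\oplus\rho_0\epsilon^{1-d}
\]
corresponds to $\Pi|\det|^{(1-n)/2}$. For each $\lambda$ we choose a stable lattice in $\rho_0$. By Proposition \ref{p:irred}, it is unique up to scaling for almost all $\lambda$.

Let $\tilde F\subset\Qb$ be the Galois closure of $F$; it contains $E'$. We have $\hat\bG=\G_m\times\GL_n^\Phi$, and $\Gamma_{E'}$ permutes the factors $\GL_n$. The representation $r_{-\mu}$ is the twist of $\bigotimes_{\tau\in\Phi}\bigwedge^{a_\tau}$ by a character of $\hat\bG$, and $\Gamma_{E'}$ permutes the tensor factors. That character is a central cocharacter of $\bG$ defined over $E'$, so the central character of $\pi_f$ turns it into an algebraic Hecke character of $E'$. Let $\chi$ be the associated character of $\Gamma_{E'}$, multiplied by $\epsilon^{\sum a_\tau(a_\tau-1)/2}$.

Choose $g_\tau\in\Gamma_\Q$ restricting to $\tau$ on $F$, and define
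\begin{equation}\label{e:phi}
\varphi:\Gamma_{E'}\ra\GL_m(\cO_\lambda)^\Phi\rtimes\Gal(\tilde F/E')\ ,\quad\gamma\mapsto\big(\rho_0(g_\tau^{-1}\gamma g_{\gamma^{-1}\tau})\big)_\tau\rtimes\gamma\ .
\end{equation}
On $\Gamma_{\tilde F}$, its components are the conjugates $\rho_0^\tau$. Let $A$ be a graded free $\Z$-module with one generator in each of the degrees $0,\dots,d-1$, and decompose
\[
\bigotimes_{\tau\in\Phi}{\bigwedge}^{a_\tau}(\Z^m\otimes A)=\bigoplus_jW_j
\]
by degree. Each $W_j$ is a representation of $\GL_m^\Phi\rtimes\Gal(\tilde F/E')$, polynomial of degree $a_\tau$ in the factor $\tau$. We set
\[
V^i_\lambda(\pi_f)=\chi\epsilon^{-j}\otimes(W_j\circ\varphi)\qquad\text{for }\ i=\dim\Sh-(d-1)\sum_\tau a_\tau+2j\ ,
\]
and $V^i_\lambda(\pi_f)=0$ for $i$ of the other parity.

\begin{prop}\label{p:rational}
For every $\lambda$, the semisimplification of $H^i(\pi_f)|_{\Gamma_{E'}}$ is the sum of $|a(\pi_f)|$ copies of $V^i_\lambda(\pi_f)[\frac1\ell]$. In particular, the degrees in which $\pi_f$ occurs all have the same parity.
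\end{prop}

\begin{proof}
By construction, $\bigoplus_iV^i_\lambda(\pi_f)$ has the Frobenius eigenvalues of $(r_{-\mu}\circ\varphi_{\pi_p})|\cdot|^{-\dim\Sh/2}$ at almost all places. By \cite[Theorem 1]{Ko} and Chebotarev's theorem, its class multiplied by $a(\pi_f)$ is $\sum(-1)^iH^i(\pi_f)$; cf.\ \cite[A.7.2]{Far}. The weight of $H^i(\pi_f)$ is $i$ up to a constant, and that of $\chi\epsilon^{-j}\otimes(W_j\circ\varphi)$ is $2j$ up to a constant. Separating the weights gives the claim up to a shift of degrees. The shift is zero, since the dimensions on both sides are symmetric about $\dim\Sh$; for the cohomology, this is the hard Lefschetz theorem.
\end{proof}

We will need the identities
\begin{equation}\label{e:moments}
\begin{aligned}
\sum_i\operatorname{rk}V^i_\lambda(\pi_f)&=\dim r_{-\mu}\ ,\\
\sum_i(i-\dim\Sh)^2\operatorname{rk}V^i_\lambda(\pi_f)&=c\,(d^2-1)\ ,
\end{aligned}
\end{equation}
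where $c>0$ depends only on the Shimura datum. For the second, let $y\in\mathfrak{sl}_n$ have eigenvalues $1-d,3-d,\dots,d-1$, each $m$ times, and embed it diagonally in $\mathfrak{sl}_n^\Phi$. The left side is the trace of $r_{-\mu}(y)^2$. As $\dim\Sh>0$, this is a fixed positive multiple of $\tr(y^2)=n(d^2-1)/3$.

Finally, we compare with Betti cohomology. For almost all $\lambda$, all $H^i_\lambda$ are torsion-free. The Hecke algebra acts semisimply in characteristic $0$, so finitely many Hecke operators with coefficients in $\Qb$ act as a full set of matrix units of $\prod\End(\pi_f^K)$. They are $\lambda$-integral and prime to $\ell$ for almost all $\lambda$, and then
\begin{equation}\label{e:isotypic}
H^i_\lambda=\bigoplus_{\pi_f}\pi^K_{f,\lambda}\otimes H^i_\lambda(\pi_f)\ ,\qquad H^i_\lambda(\pi_f)=h\,H^i_\lambda\ .
\end{equation}
Here $h=h(\pi_f)$ is a Hecke operator, independent of $\lambda$, which acts as an idempotent of rank one on $\pi_f^K$ and as zero on the other summands.

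\section{Purity modulo $\lambda$}\label{s:purity}

It is convenient to treat all large $\lambda$ at once by means of an ultraproduct, as in \cite{CHT}. If a statement fails to hold for almost all $\lambda$, there is a sequence of counterexamples whose residue characteristics tend to infinity. We fix such a sequence and a nonprincipal ultrafilter on it, and let $\K$ be the ultraproduct of the fields $k_\lambda$. It is algebraically closed of characteristic $0$ and contains $\Qb$. Any invariant of $\lambda$ taking finitely many values may be assumed constant.

Let $M$ be a $p$-adic field, with inertia group $I_M$ and a geometric Frobenius element $\phi$. A family $(U_\lambda)$ of continuous representations of $W_M$ over the fields $k_\lambda$ is \emph{bounded} if the dimensions are bounded and a fixed open subgroup $I'\subset I_M$ acts unipotently on all of them. For large $\ell$, the group $I'$ then acts by $\exp(t_\ell(\sigma)N)$, where $N$ is nilpotent and $t_\ell:I_M\ra\Z_\ell$ is the tame character. Letting $\phi^a\sigma$ act by $U_\lambda(\phi^a\sigma)\exp(-t_\ell(\sigma)N)$ defines a Weil-Deligne representation over $k_\lambda$ which is trivial on $I'$. We denote the ultraproduct of these by $\WD_\infty(U_\lambda)$. This construction is exact and commutes with tensor products.

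Let $U$ be a Weil-Deligne representation over $\K$ or $\Qb_\lambda$. It is \emph{mixed} if all eigenvalues of $\phi$ are Weil numbers in $\Qb$ of integral weight. Then $U=\bigoplus U_k$, where $U_k$ is the sum of the generalized eigenspaces of weight $k$. It is \emph{pure of weight $w$} if moreover $N^j:U_{w+j}\ra U_{w-j}$ is bijective for all $j\geq0$.

\begin{lem}\label{l:pure}
\begin{enumerate}
\item[(a)] Purity is unaffected by Frobenius semisimplification and by finite extensions of $M$. Direct summands and tensor products of pure representations are pure, and so are extensions of pure representations of the same weight.
\item[(b)] Let $U$ be pure of weight $w$, and let $U'\subset U$ be a subrepresentation whose determinant has weight $w\dim U'$. Then $U'$ and $U/U'$ are pure of weight $w$.
\item[(c)] If $U$ is mixed and $U\otimes U$ is pure of weight $2w$, then $U$ is pure of weight $w$.
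\item[(d)] A pure Frobenius semisimple representation is determined up to isomorphism by the underlying representation of $W_M$.
\end{enumerate}
\end{lem}

\begin{proof}
This is linear algebra in characteristic $0$, and (a) and (d) are standard, cf.\ \cite[\S1]{TY}. In (b), the map $N^j:U'_{w+j}\ra U'_{w-j}$ is injective, and by assumption $\sum_{j>0}j(\dim U'_{w+j}-\dim U'_{w-j})=0$. Hence it is bijective, and so is the map on the quotient. In (c), we may assume that $U$ is Frobenius semisimple. Each indecomposable summand is then pure of some weight $w'$. Its tensor square is a summand of $U\otimes U$, so $w'=w$.
\end{proof}

The next lemma supplies the hypothesis of (b). The argument is that of \cite[\S3]{Se72}.

\begin{lem}\label{l:det}
Let $\Pi$ be as in Theorem \ref{t:lgc}, let $L'/L$ be finite, and let $\sigma_\lambda$ be a subquotient of $\bar\rho_{\Pi,\lambda}^{\otimes2}|_{\Gamma_{L'}}$ of dimension $s$. Then $\WD_\infty(\det\sigma_\lambda)$ has weight $2(m-1)s$ at every finite place of $L'$.
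\end{lem}

\begin{proof}
Regard $\det\sigma_\lambda$ as an idele class character. By Theorem \ref{t:galois}(a), its conductor away from $\ell$ divides a fixed ideal $\mathfrak f$. By (FL), its restriction to the units above $\ell$ is the reduction of $x\mapsto\prod_\kappa\kappa(x)^{n_\kappa}$, where $\kappa$ runs through the embeddings $L'\ra\Qb$ and the $n_\kappa$ are bounded. We may assume that the $n_\kappa$ are constant. A global unit $x\equiv1\bmod\mathfrak f$ then satisfies $\prod\kappa(x)^{n_\kappa}=1$ in $\K$, hence in $\Qb$. So there are algebraic Hecke characters of modulus $\mathfrak f$ with this infinity type. They are finite in number, and $\det\sigma_\lambda$ is the reduction of one of them, say $\psi$, which we may assume constant.

Let $u\nmid\mathfrak f$ be a place of $L'$ at which $\Pi$ is unramified. In $\K$, the value of $\psi$ at $u$ is a product of $2s$ Weil numbers of weight $m-1$. An algebraic Hecke character has the same weight at all finite places, and the lemma follows.
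\end{proof}

\section{Local-global compatibility modulo $\lambda$}\label{s:lgc}

In this section we prove Theorem \ref{t:lgc}. We may assume $m\geq2$. We first state what we use from \cite[\S\S2, 4, 5, 7]{Ca}.

\begin{thm}[Caraiani]\label{t:caraiani}
There are a finite extension $L'/L$, a place $v'|v$, and a projective PEL Shimura variety $X/L'$ of dimension $2m-2$ with a projective model over $\cO_{L'_{v'}}$. Further, there are a local system $\cL$ attached to an algebraic representation, and a $\Qb$-valued character $\theta$ of a commutative algebra of unramified Hecke operators prime to $v'$. These data are independent of $\lambda$ and have the following properties.
\begin{enumerate}
\item[(a)] The model is \'etale locally a product of two strictly semistable schemes of relative dimension $m-1$. The closed strata $Y$ of its special fibre, which are locally the products of the closed strata of the factors, are smooth and projective.
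\item[(b)] The $j$-th graded piece of the monodromy filtration of $R\Psi\Q_\ell[2m-2]$ is a successive extension of sheaves $\Q_{\ell,Y}[\dim Y](-b)$ with $\dim Y+2b=2m-2+j$, compatibly with the Hecke correspondences.
\item[(c)] The character $\theta$ does not occur in $H^k(Y,\cL_{\Qb_\lambda})$ for $k\neq\dim Y$.
\item[(d)] The semisimplification of the $\theta$-part of $H^{2m-2}(X,\cL_{\Qb_\lambda})$ is a positive multiple of the twist of $\rho_{\Pi,\lambda}^{\otimes2}|_{\Gamma_{L'}}$ by a fixed algebraic Hecke character.
\end{enumerate}
\end{thm}

All cohomology groups here are geometric. Up to a shift and a Tate twist, $H^k(Y,\cL)$ is cut out of the cohomology of a power of the universal abelian scheme over $Y$ by an algebraic correspondence with coefficients in $\Qb$, cf.\ \cite[\S2]{TY}. The Hecke operators are also induced by algebraic correspondences on this smooth projective variety. This has three consequences. The groups $H^k(Y,\cL_{\cO_\lambda})$ are torsion-free for almost all $\lambda$, by \cite{Ga}. The characteristic polynomials of Frobenius and of each Hecke operator on $H^k(Y,\cL_{\Qb_\lambda})$ have coefficients in $\Qb$ and do not depend on $\lambda$, by \cite[Theorem 2]{KM}. The Frobenius eigenvalues have weight $k+w_\cL$, where $w_\cL$ is the weight of $\cL$, by \cite{De}.

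\begin{lem}\label{l:nearby}
For almost all $\ell$, the graded pieces of the monodromy filtration of the perverse sheaf $P=R\Psi\Z_\ell[2m-2]$ have the form
\[
\gr_jP=\bigoplus_Y\cE_{Y,j}[\dim Y]\ ,
\]
where $\cE_{Y,j}$ is a sheaf of free $\Z_\ell$-modules which is constant on each geometric component of $Y$.
\end{lem}

\begin{proof}
For large $\ell$, the logarithm $N$ of monodromy is defined on $P$. The monodromy filtration is the unique finite filtration such that $N$ lowers it by $2$ and $N^j:\gr_j\ra\gr_{-j}(-j)$ is an isomorphism for $j\geq 0$, \cite[1.6.1]{De}. It can be computed \'etale locally.

Locally, $P=P_1\boxtimes P_2$ and $N=N_1+N_2$ by the K\"unneth formula for nearby cycles, \cite[4.7]{Il}. For a strictly semistable scheme, the graded object is computed with $\Z_\ell$-coefficients in \cite[\S2.2]{Sa}. Up to Tate twists, an intersection $Z$ of $s$ components contributes $\Z_{\ell,Z}[\dim Z]\otimes J_s$ to $\gr P_i$, where $J_s=\Z[N_i]/(N_i^s)$ is graded symmetrically about $0$. On $J_s\otimes J_{s'}$, the map $N^j$ from degree $j$ to degree $-j$ is bijective over $\Q$. As $s,s'\leq m$, it is bijective over $\Z_\ell$ for almost all $\ell$. For these $\ell$, the monodromy filtration is the tensor product of the two filtrations.

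Thus $\gr_jP$ is locally a direct sum of sheaves $\Z_{\ell,Y}[\dim Y]$. There are no nonzero maps between those with different supports, so the decomposition by supports is global. Each $\cE_{Y,j}$ becomes constant on an \'etale cover, and therefore has finite geometric monodromy. This monodromy is also unipotent, by Theorem \ref{t:caraiani}(b), so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lgc}]
By Theorem \ref{t:caraiani}(c), applied to one $\lambda$, there is a Hecke operator $T$ with coefficients in $\Qb$ and $\theta(T)=1$ which is nilpotent on $H^k(Y,\cL_{\Qb_\lambda})$ for all $Y$ and all $k\neq\dim Y$. The same then holds for all $\lambda$ under consideration. We may also assume that $T$ vanishes at every system of eigenvalues other than $\theta$ in the Betti cohomology of $X$. For a finite $\cO_\lambda$-module $B$ with an action of $T$, let $B^\circ$ be the largest direct summand on which $T$ is invertible.

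The filtration of $P$ gives a Hecke equivariant spectral sequence converging to $H^\ast(X,\cL_{\cO_\lambda})$. Its first page consists of the groups $H^k(Y,\cE_{Y,j}\otimes\cL_{\cO_\lambda})$, in total degree $2m-2+k-\dim Y$. For almost all $\lambda$ they are torsion-free, by Lemma \ref{l:nearby} and Gabber's theorem. By Theorem \ref{t:caraiani}(b), $T$ is nilpotent on them when $k\neq\dim Y$. After applying $(\cdot)^\circ$, the spectral sequence is therefore concentrated in a single total degree.

It follows that $B_\lambda=H^{2m-2}(X,\cL_{\cO_\lambda})^\circ$ has a filtration with torsion-free graded pieces, such that each $N^j:\gr_jB_\lambda\ra\gr_{-j}B_\lambda(-j)$ is an isomorphism. The Frobenius eigenvalues on $\gr_jB_\lambda$ lie in a finite set of Weil numbers of weight $2m-2+w_\cL+j$, which is independent of $\lambda$. Hence $\WD_\infty(B_\lambda\otimes k_\lambda)$ is pure at $v'$.

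Twist $B_\lambda$ so as to remove the Hecke character in Theorem \ref{t:caraiani}(d). Then $B_\lambda\otimes k_\lambda$ has the same irreducible constituents as $\bar\rho_{\Pi,\lambda}^{\otimes2}|_{\Gamma_{L'}}$, and its weight is $2(m-1)$. Choose composition series for the action of $\Gamma_{L'}$; we may assume that the dimensions of the steps are constant. By Lemma \ref{l:det} and Lemma \ref{l:pure}(b), applied one step at a time, all the constituents are pure of weight $2(m-1)$. By Lemma \ref{l:pure}(a), so is $\WD_\infty(\bar\rho_{\Pi,\lambda})^{\otimes2}$.

The representations $\WD_\infty(\bar\rho_{\Pi,\lambda})$ and $R_v\otimes\K$ of $W_{L_v}$ have the same characteristic polynomials. So the first is mixed, and it is pure by Lemma \ref{l:pure}(c). By Lemma \ref{l:pure}(d), its Frobenius semisimplification is isomorphic to $R_v\otimes\K$. Such an isomorphism is a solution of finitely many polynomial equations. It therefore exists over $k_\lambda$ for a set of $\lambda$ in the ultrafilter, and there can be no sequence of counterexamples.
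\end{proof}

We record the consequence that will be applied to Shimura varieties.

\begin{prop}\label{p:criterion}
Let $L$ be a number field. Let $U_\lambda$ be a finite direct sum of tensor products of automorphic systems of $\Gamma_L$, each product having weight $w$. Let $B_\lambda$ be $\Gamma_L$-stable $\cO_\lambda$-lattices of bounded rank, such that every irreducible constituent of $B_\lambda[\frac1\ell]$ occurs in $U_\lambda$. Fix a finite place $v$ of $L$.
\begin{enumerate}
\item[(a)] If $v\nmid\ell$, then $B_\lambda[\frac1\ell]$ is pure of weight $w$ at $v$.
\item[(b)] The representation $\WD_\infty(B_\lambda\otimes k_\lambda)$ is pure of weight $w$ at $v$.
\item[(c)] For almost all $\lambda$, all powers of $N$ have torsion-free cokernel on $B_\lambda$, and the monodromy filtration on $B_\lambda\otimes k_\lambda$ is the reduction of the weight filtration.
\end{enumerate}
\end{prop}

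\begin{proof}
The representation $U_\lambda$ is semisimple and pure. Its constituents are thus pure, and (a) follows from Lemma \ref{l:pure}(a).

Form $\bar U_\lambda$ from the semisimplified reductions $\bar\rho_{\Pi,\lambda}$ by the operations that define $U_\lambda$. For large $\ell$, semisimplicity is preserved by restriction to a fixed open subgroup. It is also preserved by tensor products once $\ell$ exceeds the sum of the dimensions of the factors, by Serre's theorem, \cite{Se94}. So the constituents of $B_\lambda\otimes k_\lambda$ are direct summands of $\bar U_\lambda$. As $\WD_\infty(\bar U_\lambda)$ is pure by Theorem \ref{t:lgc}, we obtain (b).

The Frobenius eigenvalues on $B_\lambda$ lie in a fixed finite set, so we may assume that their multiplicities are constant. In a pure representation, these multiplicities determine the ranks of the powers of $N$. By (a) and (b), each $N^j$ thus has the same rank on $B_\lambda[\frac1\ell]$ and on $B_\lambda\otimes k_\lambda$. This means that its cokernel is torsion-free. Then $N$ has a Jordan basis over $\cO_\lambda$, so the monodromy filtration commutes with reduction, and (a) gives the last claim.
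\end{proof}

\section{Residual irreducibility}\label{s:irred}

\begin{prop}\label{p:irred}
Let $\Pi_0$ be a cuspidal representation of $\GL_m(\A_F)$ which is regular algebraic and conjugate selfdual up to a character twist, and let $\rho_0$ be an associated automorphic system. Assume that $\Pi=\mathrm{Sp}(\Pi_0,d)$ is a Jacquet-Langlands transfer from a central division algebra $D$ of degree $n=md$. Then, for almost all $\lambda$, the restriction of $\bar\rho_0$ to $\Gamma_{F(\zeta_{\ell^\nu})}$ is irreducible for all $\nu\geq1$.
\end{prop}

\begin{proof}
Suppose first that $\bar\rho_0$ has a direct summand of dimension $m'$, with $0<m'<m$, for a sequence of $\lambda$. Let $v$ be a finite place, and let $n_v$ be the index of $D_v$. By Theorem \ref{t:lgc}, the parameter of $\Pi_{0,v}$ has a direct summand of dimension $m'$ over $\K$. It has one over $\Qb$ as well, since indecomposable Frobenius semisimple representations stay indecomposable over $\K$. As $\Pi_{0,v}$ is tempered, $\Pi_v$ is then fully induced from a product of two Speh representations of the Levi subgroup $\GL_{m'd}\times\GL_{n-m'd}$. Its character is supported on conjugacy classes meeting this subgroup.

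On the other hand, by \cite[Theorem 5.1]{Bad}, this character is nonzero on some regular class coming from $D_v^\times$. All irreducible factors of the characteristic polynomial of such a class have degree divisible by $n_v$. Hence $n_v$ divides $m'd$. Since $D$ is a division algebra, the least common multiple of the $n_v$ is $n$. This is a contradiction, so $\bar\rho_0$ is irreducible for almost all $\lambda$.

Now take $\ell>m$ unramified in $F$, and suppose that $\bar\rho_0$ becomes reducible over the cyclic extension $F(\zeta_{\ell^\nu})$. By Clifford theory, $\bar\rho_0\cong\bar\rho_0\otimes\eta$ for a nontrivial character $\eta$ of its Galois group, and $\eta^m=1$. On inertia at a place above $\ell$, the character $\eta$ is a quotient of two characters occurring in $\bar\rho_0$. By (FL), it is a fundamental character of some level $f$ raised to the power $\sum_{i<f}c_i\ell^i$, with $|c_i|\leq2C$. Then $m\sum c_i\ell^i$ is divisible by $\ell^f-1$, and so vanishes if $2Cm<\ell-1$. Thus $\eta$ is unramified above $\ell$. This is impossible, because $F(\zeta_{\ell^\nu})/F$ is totally ramified there.
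\end{proof}

The case $d=1$ gives the second case of Corollary \ref{c:irred}. If $\Pi_v$ is square-integrable, then $R_v$ is indecomposable, so $\bar\rho_{\Pi,\lambda}$ is irreducible for almost all $\lambda$ by Theorem \ref{t:lgc}. The last paragraph of the proof then gives the first case.

\section{Semisimplicity in the case of large monodromy}\label{s:large}

In this section, $\lambda$ is arbitrary and the coefficients are $\Qb_\lambda$. The usual congruence relation is not enough for us, since $V^i_\lambda(\pi_f)$ can have repeated Frobenius eigenvalues at every place when $d>1$. We use the following known refinement.

\begin{thm}\label{t:spectral}
Let $q\neq2,\ell$ be totally split in $F$, and let $K=K_qK^q$ with $K_q$ hyperspecial. Let $\mathcal A$ be the algebra of conjugation equivariant regular maps $\hat\bG\ra\End(r_{-\mu})$ over $\Qb_\lambda$. Then $\mathcal A$ acts on $H^i(\Sh_K,\cF_\xi)$. The class functions act through the Satake isomorphism, and $g\mapsto r_{-\mu}(g)$ acts as $q^{-\dim\Sh/2}$ times the Frobenius at a given place above $q$.
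\end{thm}

This action was constructed by Xiao and Zhu, \cite[\S\S6, 7]{XZ}, and the statement about class functions is due to Wu, \cite{Wu}. The theorem also follows from the spectral action of \cite[Theorems IX.5.2 and X.0.1]{FS} and the description of the cohomology by Igusa stacks in \cite[\S\S8, 9]{DHKZ}. That description applies to $\cF_\xi$, because the level structure at $\ell$ descends to the Igusa stack at $q$.

\begin{cor}\label{c:frob}
Let $q$ be as in the theorem, and assume $\pi_f^K\neq0$. If the Satake parameter $s$ of $\pi_q$ has $n$ distinct eigenvalues in each factor $\GL_n$, then Frobenius at $q$ acts semisimply on $H^i(\pi_f)$.
\end{cor}

\begin{proof}
Let $\mathfrak a$ be the ideal of class functions vanishing at $s$. It kills $\pi_f^K\otimes H^i(\pi_f)$. As $s$ is regular semisimple, $\mathfrak a$ generates the ideal of the conjugacy class of $s$ in $\hat\bG$. Taking invariants is exact, so evaluation at $s$ embeds $\mathcal A/\mathfrak a\mathcal A$ in $\End(r_{-\mu})$. The image of $g\mapsto r_{-\mu}(g)$ is the semisimple element $r_{-\mu}(s)$.
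\end{proof}

The following argument is modelled on \cite{Ne} and \cite{FN}.

\begin{prop}\label{p:large}
Assume that the Zariski closure of $\varphi(\Gamma_{\tilde F})$ contains $\SL_m^\Phi$. Then $H^i(\pi_f)$ is a semisimple Galois representation.
\end{prop}

\begin{proof}
Let $\cG$ be the identity component of the Zariski closure of the image of $\Gamma_{\tilde F}$ in $\GL(H^i(\pi_f))\times\GL_m^\Phi\times\G_m^2$, where the maps to the last two factors are $\varphi$ and $(\chi,\epsilon)$. By Proposition \ref{p:rational}, the kernel $\mathcal U$ of $\cG\ra\GL_m^\Phi\times\G_m^2$ is unipotent. The image is reductive, with derived group $\SL_m^\Phi$. We have to show that $\mathcal U=1$.

Choose a Levi subgroup of $\cG$ and a maximal torus $\mathcal T$ in it. The Levi subgroup acts on $H^i(\pi_f)$ as on a multiple of $V^i_\lambda(\pi_f)$. Its center therefore acts by scalars, and so acts trivially on $\operatorname{Lie}\mathcal U\subset\End H^i(\pi_f)$. Every nonzero representation of an adjoint group has the weight $0$. If $\mathcal U\neq1$, the centralizer of $\mathcal T$ thus has larger dimension than $\mathcal T$. Then the conjugates of $\mathcal T$ lie in a proper closed subset $\mathcal Z$ of $\cG$, which contains all semisimple elements.

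Consider the elements of $\cG\setminus\mathcal Z$ which have $n$ distinct eigenvalues on each $\rho^\tau=\bigoplus_j\rho_0^\tau\epsilon^{-j}$. They form an open subset. It is nonempty, because $\cG$ surjects onto a group containing $\SL_m^\Phi$ and $\epsilon$ has infinite order. By Chebotarev's theorem, it contains a Frobenius element to which Corollary \ref{c:frob} applies. This element is semisimple, which is a contradiction.
\end{proof}

\section{Auxiliary primes}\label{s:aux}

Fix $\pi_f$ occurring at level $K$, and keep the notation $m$, $d$, $\rho_0$, $\rho$, $\chi$ and $h$ of Section \ref{s:rational}. Let $S$ be a finite set of primes, containing $2$, outside which all data are unramified, $K$ is hyperspecial and $h$ is the identity. We take $\lambda$ such that \eqref{e:isotypic} and Proposition \ref{p:irred} hold, all $H^i_\lambda$ are torsion-free, $\ell\notin S$, and
\[
\ell>\max\big(n^2+2n+1,[\tilde F:\Q]\big)\ .
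\]
In particular, $\epsilon$ has order greater than $n^2$ on $\Gamma_F$ modulo $\lambda$. Comparing determinants shows that the representations $\bar\rho_0\epsilon^{-j}$, for $0\leq j<d$, are pairwise nonisomorphic.

From now on $\lambda$ is fixed. We replace $\cO_\lambda$ by the ring of integers $\cO$ of a finite extension of $\Q_\ell$, enlarged whenever necessary, with residue field $k$. Write $H^i=H^i_\lambda(\pi_f)$.

Fix $\nu\geq1$. Let $\Delta$ be a cyclic group of order $\ell^\nu$ with generator $\delta$, and put
\[
\Lambda=\cO[\Delta]/(1+\delta+\dots+\delta^{\ell^\nu-1})\ .
\]
This is a local ring, finite and flat over $\cO$. The element $\delta-1$ is not a zero divisor, and $\Lambda/(\delta-1)=\cO/\ell^\nu$. The homomorphisms $\Lambda\ra\cO$ correspond to the nontrivial characters $\psi$ of $\Delta$.

The group $\bar\rho_0(\Gamma_{F(\zeta_{\ell^\nu})})$ is absolutely irreducible, and $\ell\geq2(m+1)$. By \cite[Theorem 9]{GHTT}, its semisimple elements span $M_m(k)$, and hence so do their eigenprojectors. By Chebotarev's theorem, we can choose a finite set $Q$ of places $w$ of $F$, Frobenius elements $\phi_w\in\Gamma_F$, and eigenvalues $\alpha_w$ of $\bar\rho_0(\phi_w)$, such that:
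\begin{itemize}
\item the places $w\in Q$ have degree one and lie above distinct primes $q_w\notin S$, with $q_w\equiv1\bmod\ell^\nu$;
\item the projectors $\bar e_w$ onto the $\alpha_w$-eigenspaces of the $\bar\rho_0(\phi_w)$ span $M_m(k)$.
\end{itemize}
Each $w$ is split over $F_0$, so $\GL_n(F_w)$ is a direct factor of $\bG(\Q_{q_w})$. Let $s_w$ be the multiplicity of $\alpha_w$ in $\bar\rho(\phi_w)=\bar\rho_0(\phi_w)^{\oplus d}$. Define $K_Q\subset K$ by replacing $\GL_n(\cO_{F_w})$ by the standard parahoric subgroup of type $(n-s_w,s_w)$, for each $w\in Q$. The determinants of the second blocks, followed by surjections $\mathbb F_{q_w}^\times\ra\Delta$, define a character $K_Q\ra\Delta$. This gives a local system $\underline\Lambda$ of rank one over $\Lambda$ on $\Sh_{K_Q}$.

The complex $R\Gamma(\Sh_{K_Q},\cF_{\xi,\cO}\otimes\underline\Lambda)$ is perfect over $\Lambda$. It carries an action of $h$ and, for each $w$, of the commutative algebra of Hecke operators given by the positive elements of the Levi subgroup $\GL_{n-s_w}\times\GL_{s_w}$, cf.\ \cite[\S5]{Th}, \cite{MT}. Let $\fkn_w$ be the maximal ideal of this algebra whose Satake parameter consists of $s_w$ copies of $\alpha_w$ in the second block, and of the remaining eigenvalues of $\bar\rho(\phi_w)$ in the first. Here we take $q_w^{1/2}\equiv1$. Let $\mathcal C$ be the direct summand of the complex obtained by applying the idempotent $\lim h^{j!}$ and localizing at all $\fkn_w$. Put $\tilde H^i=H^i(\mathcal C)$.

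\begin{prop}\label{p:flat}
Each $\tilde H^i$ is a free $\Lambda$-module. There is an isomorphism $\tilde H^i/(\delta-1)\cong H^i/\ell^\nu$, equivariant for $\Gamma_E$ and for the Hecke operators away from $S$, $\ell$ and the $q_w$.
\end{prop}

\begin{proof}
Pullback followed by projection gives a map from the summand of $R\Gamma(\Sh_K,\cF_{\xi,\cO/\ell^\nu})$ cut out by $\lim h^{j!}$ to $\mathcal C\otimes^{\mathbb L}_\Lambda\cO/\ell^\nu$. We claim that it is a quasi-isomorphism. This can be checked with coefficients in $k$. For simplicity of notation let $Q=\{w\}$; in general, one takes the product over $Q$ of the groups below.

Let $B$ be the corresponding summand of the cohomology over $k$ with Iwahori level at $w$. As $q_w=1$ in $k$, the Bernstein presentation identifies the Iwahori Hecke algebra with $k[\Z^n\rtimes S_n]$. As $\ell>n$, the cohomology at level $K$, resp.\ $K_Q$, is the space of invariants of $S_n$, resp.\ of $S'=S_{n-s_w}\times S_{s_w}$. The Hecke operators at $w$ act through $k[\Z^n]^{S_n}$, resp.\ $k[\Z^n]^{S'}$. Localize $B$ at the maximal ideal of the center given by $\bar\rho(\phi_w)$; this does not change $B^{S_n}$. Then $B=\bigoplus_JB_J$, where $J\subset\{1,\dots,n\}$ is the set of coordinates at which a character of $\Z^n$ takes the value $\alpha_w$. The group $S_n$ permutes these summands transitively, and $S'$ is the stabilizer of the last $s_w$ coordinates $J_0$. So the projection $B^{S_n}\ra(B_{J_0})^{S'}$ is bijective. Its target is the $\fkn_w$-part of $B^{S'}$, and the claim follows.

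By Proposition \ref{p:rational} and the absence of torsion, the cohomology of $\mathcal C\otimes^{\mathbb L}_\Lambda k$ is now concentrated in degrees of one parity. A minimal complex of free $\Lambda$-modules representing $\mathcal C$ has terms only in those degrees, so its differentials vanish. This gives both assertions.
\end{proof}

After inverting $\ell$, we have
\begin{equation}\label{e:points}
\tilde H^i[\tfrac1\ell]=\bigoplus_{x=(\psi,\pi'_f)}M_x\otimes H^i(\pi'_f)\ .
\end{equation}
Here $\psi$ is a nontrivial character of $\Delta$, the representation $\pi'_f$ occurs in the cohomology, and $M_x$ is a nonzero subspace of $\pi'_f$ which does not depend on $i$. We write $d_x$, $\rho_{0,x}$, $\rho_x$, $\chi_x$ and $\varphi_x$ for the objects attached to $\pi'_f$.

Let $\T\subset\End(\bigoplus_i\tilde H^i)$ be the $\Lambda$-algebra generated by the Hecke operators away from $S$, $\ell$ and the $q_w$. It is a subring of $\prod_x\cO$. By Proposition \ref{p:flat}, it acts on $\tilde H^i/(\delta-1)$ through a homomorphism $\vartheta:\T\ra\cO/\ell^\nu$, and so it is local. By Chebotarev's theorem, $(\tr\rho_x)_x$ and $\tilde\chi=(\chi_x)_x$ take values in $\T$. Their images under $\vartheta$ are $\tr\rho$ and $\chi$.

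\begin{lem}\label{l:shape}
We have $d_x=d$ for all $x$. There is a representation $\tilde\rho_0:\Gamma_F\ra\GL_m(\T)$ which specializes to $\rho_{0,x}$ at each $x$, and to $\rho_0\bmod\ell^\nu$ under $\vartheta$.
\end{lem}

\begin{proof}
All constituents of $\bar\rho_x\cong\bar\rho$ have dimension $m$. So $\dim\rho_{0,x}\geq m$, that is, $d_x\leq d$. Fix $\psi$, and put $b_x=|a(\pi'_f)|\dim M_x$ for the points $x$ above $\psi$. By Proposition \ref{p:flat}, the $\psi$-part of \eqref{e:points} has the same dimension as $H^i[\frac1\ell]$, for every $i$. Proposition \ref{p:rational} and \eqref{e:moments} give
\begin{equation}\label{e:count}
\sum_xb_x=|a(\pi_f)|\ ,\qquad\sum_xb_x(d_x^2-1)=|a(\pi_f)|(d^2-1)\ .
\end{equation}
Hence $d_x=d$. Then $\bar\rho_{0,x}\cong\bar\rho_0\epsilon^{-j}$ for some $0\leq j<d$, and $\det\bar\rho_x=\det\bar\rho$ forces $j=0$.

The image of $\cO[\Gamma_F]$ in the endomorphisms of $\rho\oplus\bigoplus_x\rho_x$ is a finite $\cO$-algebra. Lift to it the idempotent of its semisimple quotient which belongs to $\bar\rho_0$, and represent the lift by $z\in\cO[\Gamma_F]$. Then $z$ acts as $1$ on $\rho_0$ and on all $\rho_{0,x}$, and as $0$ on their twists by $\epsilon^{-j}$ for $0<j<d$. Therefore $(\tr\rho_{0,x}(\gamma))_x=(\tr\rho_x(z\gamma))_x$ lies in $\T$, and $\vartheta$ maps it to $\tr\rho_0(\gamma)$. As $\bar\rho_0$ is absolutely irreducible, the lemma follows from \cite[Th\'eor\`emes 1 and 2]{Car}.
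\end{proof}

Let $e_w\in M_m(\T)$ be the idempotent in $\T[\tilde\rho_0(\phi_w)]$ lifting $\bar e_w$. By Nakayama's lemma, the $e_w$ span $M_m(\T)$ over $\T$. Define $\tilde\varphi$ from $\tilde\rho_0$ by formula \eqref{e:phi}.

\begin{lem}\label{l:inertia}
For each $w\in Q$ and $\tau\in\Phi$, there is an element $t=t_{w,\tau}$ of an inertia subgroup of $\Gamma_{\tilde F}$ above $q_w$ with the following properties. The components of $\tilde\varphi(t)$ away from $\tau$ are trivial. At each $x=(\psi,\pi'_f)$, the semisimple part of the component at $\tau$ is $1+(\psi(\delta)-1)e_w$. Finally, $\tilde\chi(t)$ is a power of $\delta$.
\end{lem}

\begin{proof}
The operators given by the positive central elements of the Levi subgroup act invertibly on $M_x$. So $M_x$ injects into the corresponding Jacquet module at $w$. By Theorems \ref{t:galois} and \ref{t:bc}, the semisimplification of $\rho_x|_{W_{F_w}}$ is then a sum of characters of two kinds. Those of the first kind are unramified, and their values at $\phi_w$ do not reduce to $\alpha_w$. Those of the second kind have values at $\phi_w$ reducing to $\alpha_w$, and on inertia they equal $\psi$ composed with a fixed surjection $I_{F_w}\ra\Delta$. The same description holds for the summand $\rho_{0,x}$.

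Choose $t_w\in I_{F_w}$ mapping to $\delta$. Wild inertia acts trivially and $q_w\equiv1\bmod\ell^\nu$, so the semisimple part of $\rho_{0,x}(t_w)$ commutes with $\rho_{0,x}(\phi_w)$. Its $\psi(\delta)$-eigenspace is therefore the image of $e_w$, and its $1$-eigenspace is the kernel.

Put $t=g_\tau t_wg_\tau^{-1}$. As $w$ has degree one and $\Phi$ is a CM type, for $\tau'\neq\tau$ in $\Phi$ the element $g_{\tau'}^{-1}tg_{\tau'}$ lies in the inertia group of a place above $q_w$ different from $w$ and $w^c$. There $\rho_{0,x}$ is unramified. By class field theory, $\tilde\chi(t)$ is given by the action of a central element of $K_Q$, and this group acts through $\Delta$.
\end{proof}

\begin{cor}\label{c:ss}
The Galois representation $\tilde H^i[\frac1\ell]$ is semisimple.
\end{cor}

\begin{proof}
We check the hypothesis of Proposition \ref{p:large} at each $x$; we may assume $m\geq2$. Let $\mathfrak h\subset\mathfrak{pgl}_m^\Phi$ be the Lie algebra of the Zariski closure of the projective image of $\varphi_x(\Gamma_{\tilde F})$. It is stable under conjugation by $1+(\psi(\delta)-1)e_w$ in the factor $\tau$. This operator has the eigenvalues $\psi(\delta)^{-1},1,\psi(\delta)$, which are distinct, on the eigenspaces of $\operatorname{ad}e_w$ for $-1,0,1$. So $\mathfrak h$ is stable under $\operatorname{ad}e_w$ in the factor $\tau$. As the $e_w$ span the matrix algebra, $\mathfrak h$ is an ideal. It projects nontrivially to every factor, because $\rho_{0,x}$ has distinct Hodge-Tate weights. Hence $\mathfrak h=\mathfrak{pgl}_m^\Phi$, and taking derived groups gives the claim.
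\end{proof}

\section{Integral cohomology: Nonendoscopic case}\label{s:main}

We keep the notation of Section \ref{s:aux}. For $a<\ell$, let $\cS_a=(M_m(\cO)^{\otimes a})^{S_a}$ be the Schur algebra. It is the endomorphism ring of a projective $\cO[S_a]$-module, and hence a product of matrix algebras over $\cO$. For $y\in M_m(\cO)$, put
\[
\partial(y)=y\otimes1\otimes\dots\otimes1+\dots+1\otimes\dots\otimes1\otimes y\ .
\]
These elements generate $\cS_a$. Indeed, the $y^{\otimes a}$ span $\cS_a$ by polarization, and they are polynomials in the $\partial(y^j)$ by Newton's identities. Set
\[
\cS^0=\bigotimes_{\tau\in\Phi}\cS_{a_\tau}\ ,\qquad\cS=\cS^0\rtimes\Gal(\tilde F/E')\ ,
\]
and write $\partial_\tau$ for $\partial$ in the factor $\tau$. Since $\ell\nmid[\tilde F:E']$, the algebra $\cS$ is separable. After enlarging $\cO$, it is a product of matrix algebras. It acts on each $W_j\otimes\cO$, and $\tilde\varphi$ defines a homomorphism $\Gamma_{E'}\ra(\cS\otimes_\cO\T)^\times$.

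\begin{proof}[Proof of Theorem \ref{t:main}(i)]
By \eqref{e:isotypic}, it suffices to show that $H^i\cong V^i_\lambda(\pi_f)^{\oplus b}$, where $b=|a(\pi_f)|$. We may assume that $i$ corresponds to an integer $j$ as in Section \ref{s:rational}.

By Corollary \ref{c:ss}, Proposition \ref{p:rational} and Lemma \ref{l:shape}, the summand of \eqref{e:points} at $x$ is isomorphic to the sum of $b_x$ copies of $\chi_x\epsilon^{-j}\otimes(W_j\circ\varphi_x)$. Choose such isomorphisms. They make $\tilde H^i[\frac1\ell]$ a module over $\cS\otimes\T$, in such a way that
\begin{equation}\label{e:action}
\gamma\in\Gamma_{E'}\quad\text{acts as}\quad\tilde\chi(\gamma)\epsilon(\gamma)^{-j}\tilde\varphi(\gamma)\ .
\end{equation}
We claim that $\cS$ preserves the lattice $\tilde H^i$.

Let $t=t_{w,\tau}$ be as in Lemma \ref{l:inertia}. Since $\Sh_K$ has good reduction above $q_w$, the element $t$ acts trivially on $\tilde H^i/(\delta-1)=H^i/\ell^\nu$. So does $\tilde\chi(t)$. Hence
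\[
u=\frac{\tilde\chi(t)^{-1}t-1}{\delta-1}
\]
is an endomorphism of $\tilde H^i$. The operator $\partial_\tau(e_w)$ is diagonalizable on $\tilde H^i[\frac1\ell]$, with eigenvalues in $\{0,\dots,a_\tau\}$. On its $s$-eigenspace at the point $x$, formula \eqref{e:action} and Lemma \ref{l:inertia} show that $u$ has the single eigenvalue
\[
\frac{\psi(\delta)^s-1}{\psi(\delta)-1}\ ,
\]
whose image in $k$ is $s$. The integers $0,\dots,n$ are distinct in $k$. So the decomposition of $\tilde H^i$ according to the maximal ideals of $\cO[u]$ is the eigenspace decomposition of $\partial_\tau(e_w)$. It follows that $\partial_\tau(e_w)$ preserves $\tilde H^i$.

The $e_w$ span $M_m(\T)$, so all of $\partial_\tau(M_m(\T))$ preserves $\tilde H^i$, and hence so does $\cS^0\otimes\T$. By \eqref{e:action}, each element of $\Gal(\tilde F/E')\subset\cS$ acts as the product of an element of $\Gamma_{E'}$ and a unit of $\cS^0\otimes\T$. This proves the claim.

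Let $f$ be a primitive idempotent of $\cS$. Then $f\tilde H^i$ is a direct summand of a free $\Lambda$-module, so it is free. Its rank can be computed at any $\psi$, and by \eqref{e:count} it equals $b\cdot\operatorname{rk}f(W_j\otimes\cO)$. As $\cS$ is a product of matrix algebras, we conclude that $\tilde H^i\cong(W_j\otimes\Lambda)^{\oplus b}$ as a module over $\cS\otimes\Lambda$.

Now reduce modulo $\delta-1$. The ring $\T$ then acts through $\vartheta$, which carries $\tilde\chi$ and $\tilde\varphi$ to $\chi$ and $\varphi$. By \eqref{e:action}, we obtain an isomorphism of $\Gamma_{E'}$-modules
\[
H^i/\ell^\nu\cong\big(V^i_\lambda(\pi_f)/\ell^\nu\big)^{\oplus b}\ .
\]
The ring $\cO$ was enlarged depending on $\nu$, but by the Krull-Schmidt theorem such an isomorphism exists already over the original ring. For each $\nu$, these isomorphisms form a nonempty finite set. The inverse limit of these sets is nonempty, which proves (i).
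\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(ii) and (iii)]
For $\ell>n$, the restriction of $V^i_\lambda(\pi_f)$ to $\Gamma_{\tilde F}$ is a direct summand of a sum of copies of
\[
U_\lambda=\chi\epsilon^{-j}\otimes\bigotimes_{\tau\in\Phi}(\rho_0^\tau)^{\otimes a_\tau}\ .
\]
For almost all $\lambda$, the reduction of $\rho_0$ is irreducible, and so it is semisimple on the normal subgroup $\Gamma_{\tilde F}$. By \cite{Se94}, $U_\lambda\otimes k_\lambda$ is then semisimple for large $\ell$. By (i), $H^i_\lambda\otimes k_\lambda$ is semisimple under $\Gamma_{\tilde F}$. As $\ell\nmid[\tilde F:E]$, this gives (ii).

Statement (iii) can be checked after restriction to $\Gamma_{\tilde F}$. It is clear at the places of good reduction. At each of the finitely many other places, it follows from Proposition \ref{p:criterion}(c), applied to $B_\lambda=H^i_\lambda(\pi_f)$ and the above $U_\lambda$.
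\end{proof}

\begin{proof}[Proof of Corollary \ref{c:split}]
Fix a place of $\Qb$ above $\fkp$. As $p$ is split, there is a CM type $\Phi$ stable under its decomposition group, and then $W_{E_\fkp}\subset\Gamma_{E'}$. By Theorems \ref{t:galois} and \ref{t:bc}, the Frobenius semisimple Weil-Deligne representation $R^i$ of $V^i_\lambda(\pi_f)[\frac1\ell]$ at $\fkp$ is pure, defined over $\Qb$ and independent of $\lambda$. Moreover,
\[
\bigoplus_iR^i\cong(r_{-\mu}\circ\varphi_{\pi_p})|\cdot|^{-\dim\Sh/2}\ .
\]
The representation $\WD_\infty(H^i_\lambda(\pi_f)\otimes k_\lambda)$ is pure by Proposition \ref{p:criterion}(b). It has the same characteristic polynomials as the sum of $|a(\pi_f)|$ copies of $R^i\otimes\K$. We conclude by Lemma \ref{l:pure}(d) and \eqref{e:isotypic}.
\end{proof}

\section{Integral cohomology: Endoscopic case}\label{s:endo}

Let the Shimura variety and $\Pi$ now be as in \cite[\S10]{SS}. The decomposition \eqref{e:isotypic} still holds for almost all $\lambda$. The $\Pi$-part $H^i_\lambda(\Pi)$ is the sum of the terms indexed by those $\pi_f$ which contribute to the representation $H^\ast_\xi(\Pi)$ of loc.\ cit.

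\begin{proof}[Proof of Theorem \ref{t:endo}]
The $\GL_n$-component of $\Pi$ is either cuspidal or induced from two cuspidal representations. In both cases, the cuspidal factors are regular algebraic and conjugate selfdual up to a character twist. So the associated Galois representation $\rho$ is either an automorphic system of weight $n-1$, or a sum $\rho_1\oplus\rho_2$ of two such systems. As in Section \ref{s:rational}, form the representation $\chi\otimes\bigotimes_\tau\bigwedge^{a_\tau}\rho^\tau$ of $\Gamma_{\tilde F}$.

By \cite[\S10]{SS}, $H^i_\lambda(\Pi)$ vanishes unless $i=\dim\Sh$. Apply \cite[Theorem 1.3]{SS} at almost all totally split primes, and use Chebotarev's theorem. In (Case ST), the semisimplification of $H^{\dim\Sh}_\lambda(\Pi)[\frac1\ell]$ on $\Gamma_{\tilde F}$ is a multiple of the representation just formed. In (Case END), it is a multiple of its part of even degree or of odd degree in $\rho_2$. In either case, all constituents occur in $U_\lambda=\chi\otimes\bigotimes_\tau(\rho^\tau)^{\otimes a_\tau}$. This is a sum of tensor products of automorphic systems, all products having the same weight. Proposition \ref{p:criterion}(c), applied at the finitely many bad places, finishes the proof.
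\end{proof}

\begin{rem}\label{r:endo}
We have not proved the analogues of Theorem \ref{t:main}(i) and (ii) in this setting. Section \ref{s:aux} needs the irreducibility of $\bar\rho_0$ for almost all $\lambda$, and our proof of this uses the division algebra. For a general cuspidal $\Pi$, for example one that is unramified everywhere, Theorem \ref{t:lgc} puts no constraint on the constituents of $\bar\rho_{\Pi,\lambda}$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bad} A.~I. Badulescu, Global Jacquet-Langlands correspondence, multiplicity one and classification of automorphic representations, \emph{Invent. Math.} 172 (2008).

\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).

\bibitem{CHT} A.~Cadoret, C.-Y. Hui and A.~Tamagawa, Geometric monodromy -- semisimplicity and maximality, \emph{Ann. of Math.} 186 (2017).

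\bibitem{Ca} A.~Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, \emph{Duke Math. J.} 161 (2012).

\bibitem{Car} H.~Carayol, Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet, \emph{Contemp. Math.} 165 (1994).

\bibitem{CH} G.~Chenevier and M.~Harris, Construction of automorphic Galois representations, II, \emph{Camb. J. Math.} 1 (2013).

\bibitem{ChH} J.~Chi and T.~Haines, On the cohomology of simple Shimura varieties with non quasi-split local groups, arXiv:2501.12127.

\bibitem{CL} L.~Clozel and J.-P. Labesse, Changement de base pour les repr\'esentations cohomologiques de certains groupes unitaires, \emph{Ast\'erisque} 257 (1999), Appendice A.

\bibitem{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, Igusa stacks and the cohomology of Shimura varieties, arXiv:2408.01348.

\bibitem{DHKZ2} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, Igusa stacks and the cohomology of Shimura varieties II, arXiv:2603.24921.

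\bibitem{De} P.~Deligne, La conjecture de Weil. II, \emph{Publ. Math. IH\'ES} 52 (1980).

\bibitem{Far} L.~Fargues, Cohomologie des espaces de modules de groupes $p$-divisibles et correspondances de Langlands locales, \emph{Ast\'erisque} 291 (2004).

\bibitem{FS} L.~Fargues and P.~Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.

\bibitem{FN} K.~Fayad and J.~Nekov\'a\v{r}, Semisimplicity of certain Galois representations occurring in \'etale cohomology of unitary Shimura varieties, \emph{Amer. J. Math.} 141 (2019).

\bibitem{FL} J.-M. Fontaine and G.~Laffaille, Construction de repr\'esentations $p$-adiques, \emph{Ann. Sci. \'ENS} 15 (1982).

\bibitem{Ga} O.~Gabber, Sur la torsion dans la cohomologie $l$-adique d'une vari\'et\'e, \emph{C. R. Acad. Sci. Paris} 297 (1983).

\bibitem{GHTT} R.~Guralnick, F.~Herzig, R.~Taylor and J.~Thorne, Adequate subgroups, appendix to \cite{Th}.

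\bibitem{HL} M.~Harris and J.-P. Labesse, Conditional base change for unitary groups, \emph{Asian J. Math.} 8 (2004).

\bibitem{HT} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem{Hui} C.-Y. Hui, Monodromy of subrepresentations and irreducibility of low degree automorphic Galois representations, \emph{J. London Math. Soc.} 108 (2023).

\bibitem{Il} L.~Illusie, Autour du th\'eor\`eme de monodromie locale, \emph{Ast\'erisque} 223 (1994).

\bibitem{Ito} K.~Ito, On a torsion analogue of the weight-monodromy conjecture, \emph{Doc. Math.} 26 (2021).

\bibitem{KM} N.~Katz and W.~Messing, Some consequences of the Riemann hypothesis for varieties over finite fields, \emph{Invent. Math.} 23 (1974).

\bibitem{Ko} R.~Kottwitz, On the $\lambda$-adic representations associated to some simple Shimura varieties, \emph{Invent. Math.} 108 (1992).

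\bibitem{Lab} J.-P. Labesse, Changement de base CM et s\'eries discr\`etes, in \emph{On the stabilization of the trace formula}, International Press, 2011.

\bibitem{Lee} S.~Y. Lee, Semisimplicity of \'etale cohomology of certain Shimura varieties, arXiv:2206.07283.

\bibitem{LTXZZ1} Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang and X.~Zhu, On the Beilinson-Bloch-Kato conjecture for Rankin-Selberg motives, \emph{Invent. Math.} 228 (2022).

\bibitem{LTXZZ2} Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang and X.~Zhu, Deformation of rigid conjugate self-dual Galois representations, \emph{Acta Math. Sin.} 40 (2024).

\bibitem{MT} K.~Miagkov and J.~Thorne, Automorphy lifting with adequate image, \emph{Forum Math. Sigma} 11 (2023).

\bibitem{MW} C.~M{\oe}glin and J.-L. Waldspurger, Le spectre r\'esiduel de $\GL(n)$, \emph{Ann. Sci. \'ENS} 22 (1989).

\bibitem{Ne} J.~Nekov\'a\v{r}, Eichler-Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties, \emph{Ann. Sci. \'ENS} 51 (2018).

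\bibitem{PSW} S.~Patrikis, A.~Snowden and A.~Wiles, Residual irreducibility of compatible systems, \emph{Int. Math. Res. Not.} (2018).

\bibitem{Sa} T.~Saito, Weight spectral sequences and independence of $\ell$, \emph{J. Inst. Math. Jussieu} 2 (2003).

\bibitem{SS} P.~Scholze and S.~W. Shin, On the cohomology of compact unitary group Shimura varieties at ramified split places, \emph{J. Amer. Math. Soc.} 26 (2013).

\bibitem{Se72} J.-P. Serre, Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques, \emph{Invent. Math.} 15 (1972).

\bibitem{SeMot} J.-P. Serre, Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $l$-adiques, in \emph{Motives}, Proc. Sympos. Pure Math. 55, 1994.

\bibitem{Se94} J.-P. Serre, Sur la semi-simplicit\'e des produits tensoriels de repr\'esentations de groupes, \emph{Invent. Math.} 116 (1994).

\bibitem{Shen} X.~Shen, On the cohomology of some simple Shimura varieties with bad reduction, arXiv:1411.0245.

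\bibitem{Shin} S.~W. Shin, Galois representations arising from some compact Shimura varieties, \emph{Ann. of Math.} 173 (2011).

\bibitem{TY} R.~Taylor and T.~Yoshida, Compatibility of local and global Langlands correspondences, \emph{J. Amer. Math. Soc.} 20 (2007).

\bibitem{Th} J.~Thorne, On the automorphy of $l$-adic Galois representations with small residual image, \emph{J. Inst. Math. Jussieu} 11 (2012).

\bibitem{Wu} Z.~Wu, $S=T$ for Shimura varieties and $p$-adic shtukas, arXiv:2110.10350.

\bibitem{XZ} L.~Xiao and X.~Zhu, Cycles on Shimura varieties via geometric Satake, arXiv:1707.05700.

\bibitem{Za} Yu.~G. Zarhin, A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction, \emph{Invent. Math.} 79 (1985).

\end{thebibliography}

\end{document}
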